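\documentclass[12pt]{amsart}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{question}[theorem]{Question}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\dbar}{\bar\partial}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\Mult}{Mult}
\DeclareMathOperator{\dist}{dist}

\title[Cyclic functions and outer functions]{Cyclic functions and outer functions in the Drury--Arveson space}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We show that both halves of Beurling's theorem on cyclic vectors fail in the Drury--Arveson space $H^2_d$ for $d\ge2$. The singular function of a singular measure on a smooth transversal curve can be cyclic, and Gevrey regularity of order $2$ is the exact smoothness of the curve that rules this out. This answers a question of Aleman, Hartz, McCarthy and Richter, and it implies that no complete metric makes the Smirnov class of $H^2_d$ a topological algebra. In the other direction, we construct a non-cyclic function that has positive real part, is continuous on the closed ball, and vanishes only on a set of capacity zero.
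\end{abstract}

\maketitle

\section{Introduction}

\subsection{Known results on the disk}

By Beurling's theorem \cite{Beu}, the cyclic vectors of the Hardy space $H^2$ are the outer functions. In particular, if $\nu$ is a finite positive measure on the unit circle $\T$, then
\[
S_\nu(\lambda)=\exp\Big(-\int_\T\frac{\xi+\lambda}{\xi-\lambda}\,d\nu(\xi)\Big)
\]
is cyclic exactly when $\nu$ is absolutely continuous. Truncating $\log|f|$ shows that a bounded function $f$ is outer if and only if there are \emph{zero-free} bounded holomorphic functions $\varphi_n$ with
\begin{equation}\label{eq:outer}
\|\varphi_nf\|_\infty\le1\qquad\text{and}\qquad \varphi_n(0)f(0)\to1 .
\end{equation}
Infinite products of such approximants are again free of zeros, and so countably many outer functions always have a common outer multiple. Correspondingly, the Smirnov class $N^+(\D)$ is a complete metric algebra. Yanagihara \cite{Yan} identified its dual with the sequences that are $O(e^{-c\sqrt n})$ for some $c>0$. McCarthy \cite{McC} used this to describe the common range of the co-analytic Toeplitz operators.

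Each half of Beurling's theorem fails in a neighboring space. In the larger Bergman space, some singular inner functions are cyclic; they were determined by Korenblum \cite{Kor} and Roberts \cite{Rob}. In the smaller Dirichlet space, a cyclic function is outer and its boundary zero set has capacity zero. Brown and Shields \cite{BS} asked whether these two conditions suffice. Chen, Fang and Guo \cite{CFG} recently showed that they do not; see also Malman \cite{Mal}.

\subsection{New results on the ball}

Throughout, $2\le d<\infty$. The Drury--Arveson space $H^2_d$ is the Hilbert space on the unit ball $\B_d\subset\C^d$ with kernel $k_w(z)=(1-\la z,w\ra)^{-1}$. We write $\|\cdot\|$ for its norm and $[f]$ for the closure of $\Mult(H^2_d)f$, and we call $f$ cyclic if $1\in[f]$. The Nevanlinna class $N(H^2_d)$ consists of the quotients $g/m$, where $g\in H^2_d$ and $m$ is a zero-free multiplier. Requiring $m$ to be cyclic gives the Smirnov class $N^+(H^2_d)$.

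Let us call $f\in H^\infty(\B_d)$ \emph{outer} if \eqref{eq:outer} holds for some zero-free $\varphi_n\in H^\infty(\B_d)$. A bounded function with positive real part is outer, as one sees by taking $\varphi_n=(f+1/n)^{-1}$.

Aleman, Hartz, McCarthy and Richter \cite{AHMR} extended the common range theorem to $H^2_d$. A main tool was the following density result \cite[Lemma 3.3]{AHMR}, which has since been used in \cite{APRSS2,DR}: for every cyclic multiplier $m$ there are multipliers $\varphi_n$ with
\begin{equation}\label{eq:kap}
\|\varphi_nm\|_{\Mult(H^2_d)}\le1\qquad\text{and}\qquad\varphi_nm\to1\ \text{ pointwise on }\B_d .
\end{equation}
They asked the following \cite[Question 9.1]{AHMR}.

\begin{question}\label{q:main}
Can the multipliers $\varphi_n$ in \eqref{eq:kap} be taken to be cyclic?
\end{question}

A positive answer would show that cyclic multipliers are outer. We prove that they need not be.

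\begin{theorem}\label{thm:zerofree}
For every $\eps>0$ there is a cyclic multiplier $m$ of $H^2_d$ such that every zero-free multiplier $\varphi$ satisfies
\[
|\varphi(0)m(0)|\le\eps\,\min\big(\|\varphi m\|_\infty,\ \|\varphi m\|\big).
\]
\end{theorem}

In particular $\|1-\varphi m\|^2\ge1-\eps^2$ for all such $\varphi$. So although there are polynomials $p_n$ with $p_nm\to1$, all but finitely many of them must vanish somewhere in the ball.

The examples are singular functions. For a finite positive measure $\mu$ on $\partial\B_d$, put
\[
F_\mu(z)=\int\frac{1+\la z,\zeta\ra}{1-\la z,\zeta\ra}\,d\mu(\zeta),\qquad S_\mu=e^{-F_\mu}.
\]
We identify $\T$ with $\mathbb R/2\pi\mathbb Z$. A \emph{transversal curve} is an injective $C^\infty$ map $\gamma:\T\to\partial\B_d$ with $\Im\la\gamma'(t),\gamma(t)\ra>0$ for all $t$. We write $\gamma_*\nu$ for the image of a measure $\nu$ under $\gamma$. For the circle $\gamma(t)=(e^{it},0,\dots,0)$ we have $S_{\gamma_*\nu}(z)=S_\nu(z_1)$, and Beurling's theorem decides when this function is cyclic. Our main result determines the smoothness classes of curves for which the answer stays the same. The dividing line is the decay condition of the common range theorem.

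\begin{theorem}\label{thm:curves}
\textup{(a)} Let $\gamma$ be a transversal curve whose Fourier coefficients satisfy
\begin{equation}\label{eq:gevrey}
|\widehat\gamma(n)|=O\big(e^{-c\sqrt{|n|}}\big)
\end{equation}
for some $c>0$. Then $S_{\gamma_*\nu}$ is cyclic in $H^2_d$ if and only if $\nu$ is absolutely continuous.

\textup{(b)} Let $(c_n)$ be any sequence of positive numbers tending to $0$. There are a transversal curve with $|\widehat\gamma(n)|=O(e^{-c_{|n|}\sqrt{|n|}})$ and a singular probability measure $\nu$ on $\T$ such that $S_{\gamma_*\nu}$ is cyclic in $H^2_d$.
\end{theorem}

The behavior in (b) is generic in the sense of Baire category; see Theorem \ref{thm:generic}. In particular $\gamma$ can be as close to a circle as we please in the $C^\infty$ topology.

In \cite{AHMR}, the role of the complete metric on $N^+(\D)$ is taken over by a metric on a strictly larger algebra, the uniform Smirnov class. Our examples show that $N^+(H^2_d)$ itself carries no such metric.

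\begin{theorem}\label{thm:top}
In any vector space topology for which the point evaluations are continuous, $N^+(H^2_d)$ is of first category in itself. Moreover, $N^+(H^2_d)$ has no completely metrizable vector space topology for which multiplication by each coordinate function is continuous.
\end{theorem}

We turn to the other half of Beurling's theorem. Chalmoukis and Hartz \cite{CH} defined a capacity for $H^2_d$ and proved that the boundary zero set of a cyclic function has capacity zero. Put
\[
Q(\zeta,r)=\{z\in\C^d:|1-\la z,\zeta\ra|<r\}\qquad(\zeta\in\partial\B_d).
\]
We say that a subset of the sphere has \emph{zero length} if it can be covered by sets $Q(\zeta_i,r_i)$ with $\sum r_i$ arbitrarily small. Compact sets of zero length have capacity zero (Lemma \ref{lem:length}). The next theorem shows that the Brown--Shields conjecture fails in $H^2_d$ even for functions with values in a thin sector.

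\begin{theorem}\label{thm:sector}
For every $\alpha>0$ there is a non-cyclic function $f\in H^2_d\cap C(\overline{\B_d})$ such that $f\neq0$ and $|\arg f|\le\alpha$ on $\B_d$, and the zero set of $f$ in $\partial\B_d$ has zero length. Some cyclic function in $H^2_d\cap C(\overline{\B_d})$ has the same zero set.
\end{theorem}

Let us compare these results with earlier work. Singular inner functions that are cyclic in the Bergman space were transferred to the ball in \cite[Proposition 6.12]{APRSS1} and \cite[Section 7]{DR}. The functions obtained there have an inner slice, so they are not cyclic in $H^2_d$. For $d\ge3$, examples in the Dirichlet space can be moved to $H^2_d$ by composing with $3^{3/2}z_1z_2z_3$ (see \cite{APRSS1}), but each boundary zero then becomes a two-dimensional torus. A zero-free $f\in H^2_d$ with bounded argument is cyclic if and only if $\log f\in N^+(H^2_d)$ \cite{APRSS2}; by Theorem \ref{thm:sector}, this condition cannot be read off from the zero set. Gevrey order $2$ also occurs in the theorem of Coman, Levenberg and Poletsky on pluripolar graphs \cite{CLP}, which we do not use.

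Section \ref{sec:basic} collects basic facts. Part (a) of Theorem \ref{thm:curves} is proved in Section \ref{sec:curves} and part (b) in Section \ref{sec:cyclic}. Theorems \ref{thm:zerofree} and \ref{thm:top} are deduced in Section \ref{sec:smirnov}. Section \ref{sec:sector}, which can be read on its own, proves Theorem \ref{thm:sector}. An appendix contains an estimate for cutoff functions. The letters $c$ and $C$ denote positive constants that may change from line to line.

\section{Basic properties of singular functions}\label{sec:basic}

We use the following standard facts; see \cite[Sections 2 and 6]{AHMR}. The monomials are orthogonal, with $\|z^\alpha\|^2=\alpha!/|\alpha|!$. A homogeneous polynomial $p$ of degree $n$ satisfies
\begin{equation}\label{eq:hom}
\|p\|_\infty\le\|p\|_{\Mult(H^2_d)}=\|p\|\approx(n+1)^{(d-1)/2}\|p\|_{L^2(\partial\B_d)} .
\end{equation}
If $u\in H^\infty(\D)$ and $\zeta\in\partial\B_d$, then $u(\la z,\zeta\ra)$ has multiplier norm at most $\|u\|_\infty$.

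Let $R=\sum z_j\partial_j$ and $dV_d=(1-|z|^2)^d\,dV$, where $V$ is volume. For $p$ as in \eqref{eq:hom}, polar coordinates give $\int_{\B_d}|p|^2dV_d\approx(n+1)^{-2d}\|p\|^2$. Hence
\begin{equation}\label{eq:besov}
\|g\|^2\approx|g(0)|^2+\int_{\B_d}|R^dg|^2\,dV_d ,
\end{equation}
and $R^k:H^2_d\to L^2(V_d)$ is compact for $0\le k<d$.

\begin{lemma}\label{lem:contr}
$S_\mu$ is a contractive multiplier, and $\|1-S_\mu\|^2\le2\mu(\partial\B_d)$.
\end{lemma}

\begin{proof}
If $\mu$ is finitely supported, then $S_\mu$ is a product of contractive multipliers of the form $u(\la z,\zeta\ra)$. In general it is a pointwise limit of such products. Therefore $\|1-S_\mu\|^2\le2-2S_\mu(0)\le2\mu(\partial\B_d)$.
\end{proof}

If $\mu_n\to\mu$ weak-$*$, then $S_{\mu_n}\to S_\mu$ weakly, but usually not in norm. A factor that vanishes on the support of $\mu$ restores norm convergence.

\begin{lemma}\label{lem:cont}
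Let $\mu_n\to\mu$ weak-$*$. Let $b$ be holomorphic near $\overline{\B_d}$ and vanish on the support $K$ of $\mu$. Then $\|b(S_{\mu_n}-S_\mu)\|\to0$.
\end{lemma}

\begin{proof}
There are $\eps_n\to0$ such that the mass of $\mu_n$ outside the $\eps_n$-neighborhood of $K$ tends to $0$. By Lemma \ref{lem:contr}, discarding this mass changes $S_{\mu_n}$ by $o(1)$ in norm, so we discard it. Put $g_n=S_{\mu_n}-S_\mu$. We have $|1-\la z,\zeta\ra|\ge|z-\zeta|^2/2$ on the closed ball. It follows that, for each $\eps>0$, the functions $g_n$ and all their derivatives tend to $0$ uniformly on $\{z\in\B_d:\dist(z,K)\ge\eps\}$. Since $\|g_n\|\le2$, they also tend to $0$ weakly.

Expand $R^d(bg_n)$ by the Leibniz rule. The terms containing $R^kg_n$ with $k<d$ tend to $0$ in $L^2(V_d)$ by compactness. As $|b|\le C\eps$ within distance $\eps$ of $K$, the remaining term satisfies
\[
\limsup_{n\to\infty}\int_{\B_d}|b\,R^dg_n|^2\,dV_d\le C\eps^2 .
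\]
Let $\eps\to0$ and use \eqref{eq:besov}.
\end{proof}

We shall also need the Sarason function from \cite{AHMRfac}. We recall the short proof of its basic property.

\begin{lemma}\label{lem:sarason}
For $g\in H^2_d$, the holomorphic function $V_g(z)=2\la g,k_zg\ra-\|g\|^2$ satisfies $V_g(0)=\|g\|^2$ and $\Re V_g\ge|g|^2$.
\end{lemma}

\begin{proof}
Fix $z$, put $u=k_zg$, and let $T$ be multiplication by $\la\cdot,z\ra$. Then $g=u-Tu$ and $\|T\|\le|z|$, so
\[
\Re V_g(z)=\|u\|^2-\|Tu\|^2\ge(1-|z|^2)\|u\|^2\ge(1-|z|^2)^2|u(z)|^2=|g(z)|^2 .\qedhere
\]
\end{proof}

\section{Beurling's theorem along Gevrey curves}\label{sec:curves}

In this section $\gamma$ is a fixed transversal curve, and constants may depend on it. We pass to one variable by means of an almost analytic disk attached to $\gamma$. This device is due to Nagel and Rudin \cite{NR}. The extension below is of the kind studied by Dyn'kin \cite{Dyn}.

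\begin{lemma}\label{lem:disk}
The curve $\gamma$ extends to a $C^\infty$ map $\Gamma:\overline\D\to\overline{\B_d}$ that vanishes near $0$ and satisfies
\[
1-|\Gamma(\lambda)|\ge c(1-|\lambda|),\qquad|\dbar\Gamma(\lambda)|\le C_N(1-|\lambda|)^N\quad\text{for all }N.
\]
If \eqref{eq:gevrey} holds, we can arrange that $|\dbar\Gamma(\lambda)|\le Ce^{-a/(1-|\lambda|)}$ for some $a>0$.
\end{lemma}

\begin{proof}
Let $\kappa:[0,\infty)\to[0,1]$ be smooth, equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. For $\lambda=e^{it-s}$ with $0\le s\le1$, set
\[
\Gamma_0(\lambda)=\sum_{n\in\mathbb Z}\widehat\gamma(n)\lambda^n\kappa(b_ns).
\]
In general we take $b_n=|n|$. Then $|\lambda^n|\le e^2$ on the support of the $n$-th term, so the series converges with all its derivatives. Only terms with $b_n\ge1/s$ contribute to $\dbar\Gamma_0$, which is therefore $O(s^N)$ for every $N$.

If \eqref{eq:gevrey} holds with constant $c$, we take $b_n=4\sqrt{|n|}/c$ instead. Now $|\lambda^n|\le e^{c\sqrt{|n|}/2}$ on the support of the $n$-th term, so the series again converges in $C^\infty$. Only terms with $\sqrt{|n|}\ge c/(4s)$ contribute to $\dbar\Gamma_0$, which is therefore $O(e^{-c^2/(16s)})$.

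In both cases $\partial_s\Gamma_0=i\gamma'$ at $s=0$, and so $\partial_s|\Gamma_0|^2=-2\Im\la\gamma',\gamma\ra<0$ there. Thus $\Gamma=\kappa(s/s_0)\Gamma_0$, extended by zero, has the required properties if $s_0$ is small.
\end{proof}

Since $\Gamma$ is Lipschitz, $|1-\la\Gamma(\lambda),\Gamma(\xi)\ra|\le C|\lambda-\xi|$ for $\xi\in\T$. Hence, for every positive measure $\nu$ on $\T$,
\[
\Re F_{\gamma_*\nu}(\Gamma(\lambda))\ge\int\frac{1-|\Gamma(\lambda)|^2}{|1-\la\Gamma(\lambda),\Gamma(\xi)\ra|^2}\,d\nu(\xi)\ge c_\gamma\int\frac{1-|\lambda|^2}{|\lambda-\xi|^2}\,d\nu(\xi),
\]
where $c_\gamma>0$ does not depend on $\nu$. In other words,
\begin{equation}\label{eq:pull}
|S_{\gamma_*\nu}\circ\Gamma|\le|S_{c_\gamma\nu}|\qquad\text{on }\D .
\end{equation}

We record two elementary facts. If $G$ is holomorphic on $\B_d$ and $\Re G\ge0$, then Harnack's inequality and the Schwarz lemma give
\begin{equation}\label{eq:grad}
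|\nabla G(z)|\le\frac{4\Re G(0)}{(1-|z|)^2}.
\end{equation}
If $u\in C^1(\D)$ and $\dbar u$ is bounded, then subtracting the Cauchy transform of $\dbar u$ gives
\begin{equation}\label{eq:split}
u=h+v,\qquad h\text{ holomorphic},\quad\|v\|_\infty\le C\|\dbar u\|_\infty .
\end{equation}

The first consequence is that a singular measure on a transversal curve never gives an outer function.

\begin{proposition}\label{prop:notouter}
There is $c>0$, depending only on $\gamma$, with the following property. Let $\nu$ be a singular measure on $\T$. Let $g$ be holomorphic and zero-free on $\B_d$, with $|g|\le1$ and $g/S_{\gamma_*\nu}$ bounded. Then $|g(0)|\le e^{-c\nu(\T)}$.
\end{proposition}

\begin{proof}
Write $g=e^{-G}$ and $x=\Re G(0)$. By \eqref{eq:grad} and Lemma \ref{lem:disk}, $|\dbar(G\circ\Gamma)|\le Cx$. So $G\circ\Gamma=h+v$ with $h$ holomorphic and $|v|\le Cx$. The holomorphic function $g_0=e^{-h}=(g\circ\Gamma)e^v$ satisfies
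\[
\|g_0\|_\infty\le e^{Cx},\qquad|g_0(0)|\ge e^{-(1+C)x}.
\]
By \eqref{eq:pull}, $g_0/S_{c_\gamma\nu}$ is bounded. As $S_{c_\gamma\nu}$ is inner, this quotient has the same supremum norm as $g_0$. Evaluating it at $0$ gives $c_\gamma\nu(\T)\le(1+2C)x$.
\end{proof}

\begin{proposition}\label{prop:ac}
If $\nu$ has a bounded density, then $S_{\gamma_*\nu}$ is an invertible multiplier. If $\nu$ is absolutely continuous, then $S_{\gamma_*\nu}$ is cyclic.
\end{proposition}

\begin{proof}
Let $\mu_0=\gamma_*(dt/2\pi)$. Then $F_{\mu_0}=1+2\sum_{n\ge1}p_n$, where $p_n(z)=\int\la z,\gamma(t)\ra^n\frac{dt}{2\pi}$. Apply the Cauchy--Pompeiu formula to $\la\Gamma(\lambda),z\ra^n$, which vanishes near $\lambda=0$. For $|z|\le1$ and every $N$ this gives
\[
|p_n(z)|\le Cn\int_\D|\Gamma|^{n-1}|\dbar\Gamma|\,dA\le C_Nn^{-N}.
\]
By \eqref{eq:hom}, $F_{\mu_0}$ is a multiplier. If $\mu=\gamma_*\nu\le A\mu_0$, then $S_\mu S_{A\mu_0-\mu}=e^{-AF_{\mu_0}}$ is invertible, and so is $S_\mu$.

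An absolutely continuous $\nu$ can be written as $\nu'+\nu''$, where $\nu'$ has a bounded density and $\nu''\ge0$ has arbitrarily small mass. Then $S_{\gamma_*\nu''}\in[S_{\gamma_*\nu}]$, and Lemma \ref{lem:contr} shows that $1\in[S_{\gamma_*\nu}]$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:curves}\textup{(a)}]
By Proposition \ref{prop:ac}, it remains to show that $m=S_{\gamma_*\nu}$ is not cyclic when the singular part $\nu_s$ of $\nu$ is non-zero. Take $\Gamma$ and $a$ as in the last assertion of Lemma \ref{lem:disk}. For small $\tau>0$, the inner function $\Theta=S_{\tau\nu_s}$ satisfies
\[
|m\circ\Gamma|\le|\Theta|,\qquad|\Theta(\lambda)|\ge e^{-a/(2(1-|\lambda|))}.
\]
Suppose that $m$ is cyclic. Let $b_n=\varphi_nm$ be as in \eqref{eq:kap}, and put $\eps_n=1-\Re b_n(0)$. Each function $u_n=(b_n\circ\Gamma)/\Theta$ is bounded. Applying \eqref{eq:grad} to $1-b_n$, we get $|\dbar u_n|\le C\eps_n$. By \eqref{eq:split}, $u_n=h_n+v_n$ with $h_n\in H^\infty(\D)$ and $|v_n|\le C\eps_n$. Then
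\[
\|h_n\|_\infty=\|\Theta h_n\|_\infty=\|b_n\circ\Gamma-\Theta v_n\|_\infty\le1+C\eps_n .
\]
Hence $|b_n(0)|\le|\Theta(0)|(1+2C\eps_n)$. This is impossible, because $b_n(0)\to1$ and $|\Theta(0)|<1$.
\end{proof}

\section{Cyclic singular functions}\label{sec:cyclic}

Fix a positive sequence $c_n\to0$. Let $\Omega$ be the least concave majorant on $[0,\infty)$ of the sequence $\max(c_n\sqrt n,n^{1/3})$, $n\ge0$. For every $\eps>0$ this sequence lies below a concave function of the form $C_\eps+\eps\sqrt x$. Hence
\begin{equation}\label{eq:omega}
\Omega(n)=o(\sqrt n).
\end{equation}
Being concave and non-negative, $\Omega$ is increasing and subadditive. So the norm
\[
\|u\|_\Omega=\sum_{n\in\mathbb Z}|\widehat u(n)|\,e^{\Omega(|n|)}
\]
defines a Banach algebra $A_\Omega\subset C^\infty(\T)$. It is closed under complex conjugation, and the trigonometric polynomials are dense in it.

Let $X$ be the set of transversal curves with components in $A_\Omega$. It contains the circle $(e^{it},0,\dots,0)$, and it is relatively open in the closed set $\{\gamma\in A_\Omega^d:|\gamma|\equiv1\}$. Let $P$ be the set of probability measures on $\T$ with the weak-$*$ topology. Then $X\times P$ is completely metrizable. Part (b) of Theorem \ref{thm:curves} therefore follows from the next result.

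\begin{theorem}\label{thm:generic}
The pairs $(\gamma,\nu)$ for which $\nu$ is singular and $S_{\gamma_*\nu}$ is cyclic form a residual subset of $X\times P$.
\end{theorem}

The main step is to bend a curve slightly, so that some short arcs of it lie in the zero set of a function close to $1$.

\begin{lemma}\label{lem:bend}
Let $\eta>0$. The pairs $(\gamma,\nu)$ with the following two properties are dense in $X\times P$.
\begin{enumerate}
\item[(i)] The measure $\nu$ has a bounded density.
\item[(ii)] There is a function $b$, holomorphic near $\overline{\B_d}$, that vanishes on the support of $\gamma_*\nu$ and satisfies $\|1-b\|<\eta$.
\end{enumerate}
\end{lemma}

\begin{proof}
We start with an arbitrary pair $(\gamma,\nu)$ and make several small changes.

\emph{Step 1: reduction to an algebraic curve.} If $\C^d$-valued trigonometric polynomials $p$ tend to $\gamma$ in $A_\Omega^d$, then $|p|^2\to1$ in $A_\Omega$, and so $p/|p|\to\gamma$. We may thus assume that $\gamma=p/|p|$. Then $\gamma$ is real analytic, and $\gamma_1^2,\gamma_2^2$ are rational functions of $e^{it}$. Two rational functions of one variable are algebraically dependent, so $q\circ\gamma=0$ for some non-zero polynomial $q$ on $\C^d$. This is where we use $d\ge2$.

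Choose $q$ of least degree. Then $(\nabla q)\circ\gamma$ is not identically zero, so it has finitely many zeros. We may therefore assume that $\nu=\sum_ja_j\delta_{t_j}$ is a finite sum with $a_j>0$, where the points $\zeta_j=\gamma(t_j)$ are distinct and $\nabla q(\zeta_j)\ne0$.

\emph{Step 2: the function $b$.} Fix $\eps>0$ with $\sqrt{2\eps}\,\|1-q\|_{\Mult(H^2_d)}<\eta$. For $0<\delta\le1/2$ put
\[
\chi_\delta(z)=S_{\eps\gamma_*\nu}((1-\delta)z),\qquad b_\delta=q+(1-q)\chi_\delta .
\]
Since $1-b_\delta=(1-q)(1-\chi_\delta)$, Lemma \ref{lem:contr} gives $\|1-b_\delta\|<\eta$ for all $\delta$.

Let $z\in\C^d$ with $|z-\zeta_j|\le\delta/4$. Then $(1-\delta)z\in\B_d$, and $x=(1-\delta)\la z,\zeta_j\ra$ satisfies $|1-x-\delta|\le\delta/4$. Hence $\Re\frac{1+x}{1-x}\ge\frac8{5\delta}-1\ge\frac1\delta$. It follows that
\begin{equation}\label{eq:flat}
|b_\delta(z)-q(z)|\le Ce^{-\eps a_j/\delta}\qquad\text{for }|z-\zeta_j|\le\delta/4 .
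\end{equation}

\emph{Step 3: a nearby arc on which $b_\delta$ vanishes.} Fix $j$. The complex linear form $dq(\zeta_j)$ is non-zero and annihilates $\gamma'(t_j)$. By transversality $\gamma'(t_j)\notin\zeta_j^\perp$, so the form does not vanish on $\zeta_j^\perp$. Choose $v\perp\zeta_j$ with $dq(\zeta_j)v=1$, and choose skew-Hermitian matrices $Y_1,Y_2$ with $Y_1\zeta_j=v$ and $Y_2\zeta_j=iv$. The map
\[
Z(t,w)=\exp(w_1Y_1+w_2Y_2)\,\gamma(t)
\]
is holomorphic near $(t_j,0)\in\C\times\C^2$, and it sends real arguments to the sphere. Let $\ell=c\delta$, where $c>0$ is a small constant independent of $\delta$ and $j$. Then $Z$ maps
\[
\Delta=\{(t,w):|t-t_j|<4\ell,\ |w|<4\ell\}
\]
into the ball $|z-\zeta_j|\le\delta/4$.

For $u$ holomorphic near that ball, put $U=u\circ Z$ and $U^*(t,w)=\overline{U(\bar t,\bar w)}$, and define
\[
u^\sharp=\Big(\frac{U+U^*}2,\ \frac{U-U^*}{2i}\Big):\Delta\to\C^2 .
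\]
This map is holomorphic and equals $(\Re U,\Im U)$ at real points. By construction $q^\sharp(t,0)=0$, and $D_wq^\sharp(t_j,0)$ is the identity. By \eqref{eq:flat}, there is $\eps'>0$, independent of $\delta$, with $|b_\delta^\sharp-q^\sharp|\le Ce^{-\eps'/\ell}$ on $\Delta$.

For $|t-t_j|<4\ell$, consider the map $w\mapsto w-b_\delta^\sharp(t,w)$ on the ball $|w|\le\ell$. By Cauchy's estimate, its derivative has norm $O(\ell)+O(\ell^{-1}e^{-\eps'/\ell})$. It moves the origin by at most $Ce^{-\eps'/\ell}$. For small $\delta$ it is therefore a contraction of this ball into itself, with constant $1/2$. Its fixed point $w(t)$ is the uniform limit of the iterates of $0$. So $w(t)$ is holomorphic in $t$ and real for real $t$, and
\[
|w(t)|\le2Ce^{-\eps'/\ell},\qquad b_\delta^\sharp(t,w(t))=0\qquad(|t-t_j|<4\ell).
\]

\emph{Step 4: gluing.} Let $\kappa$ be the cutoff function given by Lemma \ref{lem:cutoff} with $\tau=\eps'/2$. Put
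\[
H_j(t)=\kappa(t-t_j)\big(w_1(t)Y_1+w_2(t)Y_2\big).
\]
This function is skew-Hermitian and is supported in $|t-t_j|\le3\ell$. Its entries have $A_\Omega$-norm $O(e^{-\eps'/(2\ell)})$. So the sphere-valued maps $\gamma_\delta=\exp(\sum_jH_j)\gamma$ tend to $\gamma$ in $A_\Omega^d$ as $\delta\to0$, and they belong to $X$ for small $\delta$.

For small $\delta$ the supports of the $H_j$ are disjoint. Then $\gamma_\delta(t)=Z(t,w(t))$ on the arc $|t-t_j|\le\ell$, and so $b_\delta\circ\gamma_\delta=0$ there. Let $\nu_\delta$ be obtained by spreading each mass $a_j$ uniformly over this arc. The pairs $(\gamma_\delta,\nu_\delta)$ satisfy (i) and (ii) and tend to $(\gamma,\nu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
For $\eta>0$, let $\mathcal U_\eta$ be the set of pairs with $\dist(1,[S_{\gamma_*\nu}])<\eta$. Let $(\gamma,\nu)$ and $b$ be as in Lemma \ref{lem:bend}. By Proposition \ref{prop:ac}, $\varphi=1/S_{\gamma_*\nu}$ is a multiplier. If $(\gamma_n,\nu_n)\to(\gamma,\nu)$, then the measures $\mu_n=(\gamma_n)_*\nu_n$ tend weak-$*$ to $\gamma_*\nu$. Lemma \ref{lem:cont} gives
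\[
\varphi\,b\,S_{\mu_n}\to b\qquad\text{in }H^2_d .
\]
Hence $(\gamma_n,\nu_n)\in\mathcal U_\eta$ for large $n$. So $(\gamma,\nu)$ is an interior point of $\mathcal U_\eta$, and $\mathcal U_\eta$ has dense interior.

Let $\mathcal V_\eta$ be the set of $\nu\in P$ that give mass greater than $1-\eta$ to some open set of Lebesgue measure less than $\eta$. This set is open, and it is dense because it contains the finitely supported measures. Every pair in the residual set $\bigcap_k\big(\mathcal U_{1/k}\cap(X\times\mathcal V_{1/k})\big)$ has the stated properties.
\end{proof}

\section{Zero-free approximation and the Smirnov class}\label{sec:smirnov}

Fix a transversal curve $\gamma$ and a singular probability measure $\nu$ such that $S=S_{\gamma_*\nu}$ is cyclic. Then every power $S^k$ is a cyclic multiplier. Applying Proposition \ref{prop:notouter} to $k\nu$, we find $c>0$ such that for all $k\ge1$ and all zero-free holomorphic $g$,
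\begin{equation}\label{eq:key}
|g|\le1\ \text{ and }\ g/S^k\in H^\infty(\B_d)\quad\Longrightarrow\quad|g(0)|\le e^{-ck}.
\end{equation}
In particular, no zero-free bounded function is divisible in $H^\infty(\B_d)$ by all of the cyclic multipliers $S,S^2,S^3,\dots$.

\begin{proof}[Proof of Theorem \ref{thm:zerofree}]
Let $m=S^k$, where $e^{-ck}\le\eps$, and let $\varphi$ be a zero-free multiplier. The bound in terms of $\|\varphi m\|_\infty$ is immediate from \eqref{eq:key}. For the other bound, assume that $\|\varphi m\|=1$. Let $V=V_{\varphi m}$ be as in Lemma \ref{lem:sarason}, and put $g=\varphi m\,e^{(1-V)/2}$. Then $|g|^2\le(\Re V)e^{1-\Re V}\le1$, the quotient $g/m$ is bounded, and $g(0)=\varphi(0)m(0)$. Now apply \eqref{eq:key}.
\end{proof}

Cyclic functions have no zeros, so the answer to Question \ref{q:main} is negative.

\begin{proof}[Proof of Theorem \ref{thm:top}]
Suppose that $N^+(H^2_d)$ carries a vector space topology with continuous point evaluations. Let $\mathcal C_n$ be the set of $f\in N^+(H^2_d)$ such that $\log^+|f|\le u$ for some pluriharmonic $u$ with $u(0)\le n$. These sets cover $N^+(H^2_d)$. Indeed, if $f=g/m$ with $m$ cyclic and $\|m\|_\infty\le1$, then $\log^+|f|\le\Re V_g-\log|m|$. Each $\mathcal C_n$ is closed, because the non-negative pluriharmonic functions with $u(0)\le n$ form a compact family.

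Suppose that some $\mathcal C_n$ has an interior point. Then $\mathcal C_n-\mathcal C_n$ is a neighborhood of $0$, and it is contained in $\mathcal C_{2n+1}$. As $S^{-k}\in N^+(H^2_d)$, for each $k$ there is $\eps_k>0$ with $\eps_kS^{-k}\in\mathcal C_{2n+1}$. Write the corresponding majorant as $\Re G$ with $G$ holomorphic. Then \eqref{eq:key} applies to $g=e^{-G}$ and gives $ck\le2n+1$. This is false for large $k$. So every $\mathcal C_n$ is nowhere dense, which proves the first assertion.

For the second assertion, suppose that such a topology exists. By Baire's theorem and the first assertion, it suffices to show that evaluation at each $a\in\B_d$ is continuous. Let $\phi$ be the standard automorphism of $\B_d$ exchanging $a$ and $0$. The identity
\[
\la\phi(z),\phi(w)\ra\,k_w(z)=k_w(z)-(1-|a|^2)k_a(z)\overline{k_a(w)}
\]
(see \cite[Theorem 2.2.2]{Rud}) shows that the row multiplier $\phi$ has range $k_a^\perp$. The entries of $\phi$ are products of $k_a$ with linear forms in $z-a$. So every $g\in H^2_d$ with $g(a)=0$ has the form $\sum(z_j-a_j)g_j$ with $g_j\in H^2_d$. Consequently the continuous linear map
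\[
\C\times N^+(H^2_d)^d\to N^+(H^2_d),\qquad(x,f_1,\dots,f_d)\mapsto x+\sum_j(z_j-a_j)f_j,
\]
is onto. By the open mapping theorem it is open. Its composition with evaluation at $a$ is the continuous functional $x$, so evaluation at $a$ is continuous.
\end{proof}

\section{A non-cyclic function with positive real part}\label{sec:sector}

We first check that sets of zero length are no obstacle to cyclicity. The construction is the usual one for peak functions; compare \cite[Chapter 10]{Rud}.

\begin{lemma}\label{lem:length}
Every compact set $Z\subset\partial\B_d$ of zero length is the zero set of a cyclic multiplier that is continuous on $\overline{\B_d}$. In particular, $Z$ has capacity zero.
\end{lemma}

\begin{proof}
Choose sets $Q(\zeta_i,r_i)$ with $\sum r_i<\infty$ that cover each point of $Z$ infinitely often. Since $|1-\la z,w\ra|^{1/2}$ satisfies the triangle inequality on $\overline{\B_d}$, we may take $\zeta_i\in Z$. Let
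\[
G(z)=\sum_i\frac{r_i}{1+r_i-\la z,\zeta_i\ra}.
\]
The series converges locally uniformly on $\overline{\B_d}\setminus Z$. On the closed ball its $i$-th term has positive real part, and this real part is at least $1/4$ in $Q(\zeta_i,r_i)$. So $g=1/(1+G)$ extends continuously to $\overline{\B_d}$, with zero set $Z$.

Multiplication by a partial sum $G_n$ is an operator with positive real part, so $G_n/(1+G_n)$ is a contractive multiplier. Hence $1-g$ is a contractive multiplier different from $1$. By \cite[Lemma 2.3]{AHMRsm}, this implies that $g$ is cyclic. The last assertion follows from \cite[Theorem 1.5]{CH}.
\end{proof}

For the rest of this section $d=2$. We shall build $f$ as an infinite product, together with a non-zero vector orthogonal to $[f]$. The construction exploits the fact that a measure can be small as a functional on $H^2_2$ and still be detected by bounded functions. That fact also underlies Hartz's example in \cite{Har}.

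A \emph{circle} is a set $\{e^{it}\zeta:t\in\T\}$ with $\zeta\in\partial\B_2$. Distinct circles are disjoint. Let $\sigma$ denote the measure $dt/2\pi$ on each circle. An \emph{arc system} $E$ is a finite union of closed arcs of circles, where single points are allowed. A \emph{weight} on $E$ is a bounded complex Borel function $\omega$ on $E$. We write $\|\cdot\|_E$ for the norm of $L^2(E,\sigma)$.

Restriction to a circle is a contraction from $H^2_2$ to $H^2$. So there is a vector $h_\omega\in H^2_2$ with
\[
\la g,h_\omega\ra=\int_Eg\,\omega\,d\sigma\qquad(g\in H^2_2).
\]
If $E$ lies on the circle through $\zeta$, we regard $\omega$ as a function of $t$ that vanishes off $E$. Then
\begin{equation}\label{eq:h}
h_\omega(z)=\sum_{p\ge0}\overline{\widehat\omega(-p)}\,\la z,\zeta\ra^p,\qquad\|h_\omega\|\le\|\omega\|_E .
\end{equation}

We need two operations on weighted arc systems. Each is first carried out on one circle, with a parameter $n\to\infty$, and produces increments that tend weakly to $0$. For several circles we choose the parameters one after another and use the following remark:
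\begin{equation}\label{eq:orth}
\text{if }x_n\to0\text{ weakly, then }\quad\|u+x_n\|^2=\|u\|^2+\|x_n\|^2+o(1).
\end{equation}
The resulting estimates do not depend on the number of circles.

The first operation cuts the arcs into short pieces and moves the pieces sideways. This makes a bounded polynomial of size about $\beta$ on the new arcs. The squared change in $h_\omega$ is only of order $\beta^{3/2}$.

\begin{lemma}\label{lem:move}
Let $\omega$ be a weight on an arc system $E$, and let $W\subset\C^2$ be an open set containing $E$. Let $\psi$ be a polynomial, $u\in H^2_2$, $0<\beta\le1/2$ and $\eps>0$, and let $K\ge8$ be an integer. Then there are an arc system $E'\subset W$, a weight $\omega'$ on $E'$ and a polynomial $B$ such that:
\begin{enumerate}
\item[(a)] $\sigma(E')=\sigma(E)$ and $\|\omega'\|_\infty\le\|\omega\|_\infty$;
\item[(b)] $\|u+h_{\omega'}-h_\omega\|^2\le\|u\|^2+2K^2\beta^{3/2}\|\omega\|_E^2+\eps$;
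\item[(c)] $|B|\le2$ on $\overline{\B_2}$, and $|B|\le\eps$ on $\overline{\B_2}\setminus W$;
\item[(d)] on $E'$ we have $\Re B\ge\beta/2$, $|B|\le2\beta$ and $|\Im B|\le4\beta/K$;
\item[(e)] $\|\psi B\|\le\|\psi\|_E+\eps$.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose first that $E$ lies on one circle. After a unitary change of variables this is the circle through $(1,0)$, and we regard $E$ as a subset of $\T$. For $n\ge1$ and $0\le j<K$ put
\[
\rho=\sqrt{1-\beta^2/n},\qquad\zeta_j=\big(\rho,\ \beta n^{-1/2}e^{-2\pi ij/K}\big).
\]
Let $A_j$ be the set of $t$ such that $nt$ is within $\pi/K$ of $2\pi j/K$ modulo $2\pi$. For $t\in E\cap A_j$, move the point $(e^{it},0)$ to $e^{it}\zeta_j$ and keep its weight. This defines an arc system $E_n$ and a weight $\omega_n$ that satisfy (a). For large $n$ we have $E_n\subset W$.

We estimate $h_{\omega_n}-h_\omega$. The reproducing property gives
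\[
\|\la z,\zeta_j\ra^p-z_1^p\|^2=2(1-\rho^p)\le2\min(1,p\beta^2/n)\le2\beta^{3/2}(p/n)^{3/4}.
\]
By \eqref{eq:h}, moving the $j$-th part changes $h_\omega$ by a vector $x_{n,j}$ with
\[
\|x_{n,j}\|^2=\sum_{p\ge0}2(1-\rho^p)\,|\widehat{\omega1_{A_j}}(-p)|^2 .
\]
We have $1_{A_j}(t)=\sum_la_le^{ilnt}$, where $|a_l|\le1/(\pi|l|)$ for $l\ne0$. If $\omega$ is replaced by a trigonometric polynomial, then for large $n$ the functions $a_le^{ilnt}\omega(t)$ have disjoint spectra. In that case
\[
\limsup_{n\to\infty}\|x_{n,j}\|^2\le2\beta^{3/2}\|\omega\|_{L^2(\T)}^2\sum_{l\ge1}\frac{l^{3/4}}{\pi^2l^2}\le2\beta^{3/2}\|\omega\|_{L^2(\T)}^2 .
\]
Since always $\|x_{n,j}\|\le2\|\omega\|_{L^2(\T)}$, this bound extends to all $\omega\in L^2(\T)$. Summing over $j$ gives
\begin{equation}\label{eq:move}
\limsup_{n\to\infty}\|h_{\omega_n}-h_\omega\|^2\le2K^2\beta^{3/2}\|\omega\|_E^2 .
\end{equation}
The points move by $o(1)$, so testing against polynomials shows that $h_{\omega_n}-h_\omega\to0$ weakly.

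Next we define $B$. Given $\eps'>0$, choose a Laurent polynomial $\chi$ with $0\le\chi\le1$ on $\T$ such that $\chi\ge3/4$ on $E$, $\chi(e^{it})\le\eps'$ whenever $(e^{it},0)\notin W$, and
\[
\int|\psi(e^{it},0)\chi(e^{it})|^2\frac{dt}{2\pi}\le\|\psi\|_E^2+\eps'.
\]
A Fej\'er mean of a suitable continuous function will do. Put
\[
P_n=\sqrt n\,z_1^{n-1}z_2,\qquad B_n=\chi(z_1)P_n .
\]
For large $n$, $B_n$ is a polynomial. We have $|P_n|\le\|P_n\|=1$ on $\overline{\B_2}$, and $B_n\to0$ uniformly on the part of the ball where $|z_1|\le r$, for each $r<1$. Therefore
\[
\limsup_{n\to\infty}\ \sup_{\overline{\B_2}}|B_n|\le1,\qquad\limsup_{n\to\infty}\ \sup_{\overline{\B_2}\setminus W}|B_n|\le\eps'.
\]
For $t\in E\cap A_j$ we have, uniformly,
\[
B_n(e^{it}\zeta_j)=\beta e^{-\beta^2/2}\chi(e^{it})\,e^{i(nt-2\pi j/K)}+o(1).
\]
The argument of the main term is at most $\pi/K$ in absolute value, and $\frac34e^{-1/8}\cos\frac\pi8>\frac35$. So for large $n$ the inequalities in (d) hold with a margin that depends only on $\beta$ and $K$.

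Finally, for fixed $a\in\mathbb Z$ and $k\ge0$,
\[
\|z_1^az_2^kP_n\|^2=\frac{n\,(n-1+a)!\,(k+1)!}{(n+a+k)!}.
\]
This tends to $1$ if $k=0$ and to $0$ if $k\ge1$. By orthogonality of monomials,
\begin{equation}\label{eq:psiB}
\lim_{n\to\infty}\|\psi B_n\|^2=\int|\psi(e^{it},0)\chi(e^{it})|^2\frac{dt}{2\pi}\le\|\psi\|_E^2+\eps',
\end{equation}
and $\psi B_n\to0$ weakly.

In general, split $E$ into its parts on distinct circles, and surround these parts by disjoint open subsets of $W$. Apply the construction to each part, with $\eps'$ sufficiently small, and let $B$ be the sum of the resulting polynomials. If the parameters $n$ are chosen large, one after another, then (a), (c) and (d) hold. Also (b) and (e) follow from \eqref{eq:orth}, \eqref{eq:move} and \eqref{eq:psiB}.
\end{proof}

The second operation shortens the arc system, at the price of a larger weight. It uses the outer function from the Carleman--Goluzin--Krylov formula.

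\begin{lemma}\label{lem:short}
Let $\omega$ be a weight on an arc system $E$, and let $0<\eps\le1/2$. There are an arc system $E'\subset E$ and a weight $\omega'$ on $E'$ with
\[
\sigma(E')\le\tfrac23\sigma(E),\qquad\|\omega'\|_\infty\le\tfrac2\eps\|\omega\|_\infty,\qquad\|h_{\omega'}-h_\omega\|\le3\eps\|\omega\|_E .
\]
\end{lemma}

\begin{proof}
Let $J$ be a closed half of $\T$. Let $O$ be the outer function with $|O|=1/\eps$ on $J$, $|O|=\eps$ off $J$, and $O(0)=1$. Put $a=\int_{\T\setminus J}O\,\frac{dt}{2\pi}$, so that $|a|\le\eps/2\le1/4$. The function $y=1_JO/(1-a)$ has mean $1$ and satisfies $|y|\le2/\eps$. Moreover
\[
y-1=\frac{O-1}{1-a}+y_1,\qquad\text{where}\quad|y_1|=\Big|\frac{a-1_{\T\setminus J}O}{1-a}\Big|\le2\eps .
\]
Suppose that $E$ lies on one circle. Let $E_n=\{t\in E:e^{int}\in J\}$ and $\omega_n(t)=\omega(t)y(e^{int})$. Then $\sigma(E_n)\to\sigma(E)/2$, and $h_{\omega_n}\to h_\omega$ weakly. If $g$ is in the unit ball of $H^2$, then $(O(\lambda^n)-1)g\in\lambda^nH^2$. Hence
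\[
\Big|\int g\,(\omega_n-\omega)\frac{dt}{2\pi}\Big|\le2\|O-1\|_\infty\Big(\sum_{p\ge n}|\widehat\omega(-p)|^2\Big)^{1/2}+2\eps\|\omega\|_E .
\]
So $\limsup\|h_{\omega_n}-h_\omega\|\le2\eps\|\omega\|_E$. For several circles, use \eqref{eq:orth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sector}]
It suffices to treat $d=2$. Indeed, a function of $(z_1,z_2)$ has the same norm in $H^2_2$ and in $H^2_d$, and restriction to $\B_2$ maps cyclic functions to cyclic functions.

Fix $0<\theta\le1/10$ with $5\theta\le\alpha$. Let $M_{k+1}=M_k^4$, where the integer $M_0$ is so large that
\[
\sum_{k\ge0}\frac9{M_k}<1\qquad\text{and}\qquad e^{-\theta M/8}\le M^{-60}\quad\text{for all }M\ge M_0 .
\]
We construct arc systems $E_k$, weights $\omega_k$ and polynomials $\psi_k$ with the following properties, where $h_k=h_{\omega_k}$.
\begin{enumerate}
\item[(1)] $\sigma(E_k)\le(2/3)^k$ and $\|\omega_k\|_\infty\le M_k$.
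\item[(2)] On $\overline{\B_2}$ we have $\psi_k\ne0$ and $|\arg\psi_k|<5\theta$.
\item[(3)] On $E_k$ we have $|\psi_k|\le M_k^{-20}$ and $|\arg\psi_k|\le\theta\sum_{i<k}9/M_i$.
\item[(4)] $\|h_{k+1}-h_k\|\le5/M_k$, and $\psi_{k+1}-\psi_k$ has norm at most $1/M_k$ both in $H^2_2$ and in $C(\overline{\B_2})$.
\end{enumerate}
Let $E_0$ be a circle, $\omega_0=1$ and $\psi_0=M_0^{-20}$. Then $h_0=1$.

Suppose that stage $k$ has been reached. By (1), we can cover $E_k$ by finitely many sets $Q(\zeta_i,r_i)$ with $\sum r_i\le4(2/3)^k$. Let $U_k$ be their union. From now on, every neighborhood $W$ will be chosen inside $U_0\cap\dots\cap U_k$. All later arc systems then stay in this open set. Write $M=M_k$ and put
\[
\beta=M^{-18},\qquad K=M^2,\qquad L=M^{19}.
\]
Starting from $(E_k,\omega_k,\psi_k)$, we perform the following step $L$ times.

\emph{One step.} Let $(E,\omega,\psi)$ be the current triple. Choose a neighborhood $W$ of $E$ so small that on $W$
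\[
|\psi|\le e^{\theta\beta/8}\max_E|\psi|,\qquad|\arg\psi|\le\max_E|\arg\psi|+\theta\beta/K .
\]
Apply Lemma \ref{lem:move} with $u=h_\omega-h_k$ and a small $\eps$, and pass to $(E',\omega',\psi')$, where $\psi'=\psi(1-\theta B)$. Besides the smallness conditions below, we require $\eps\le2^{-i}$ at the $i$-th step of the whole construction.

By (d), on $E'$ we have $|1-\theta B|^2\le1-\theta\beta/2$ and $|\arg(1-\theta B)|\le8\theta\beta/K$. Hence
\begin{equation}\label{eq:step}
\max_{E'}|\psi'|\le e^{-\theta\beta/8}\max_E|\psi|,\qquad\max_{E'}|\arg\psi'|\le\max_E|\arg\psi|+9\theta\beta/K .
\end{equation}
Since $L\beta/K=1/M$, it follows from (3) and \eqref{eq:step} that at each of the $L$ steps we have $|\psi|\le M^{-20}$ on $E$, and $|\psi|\le2M^{-20}$ and $|\arg\psi|<\theta$ on $W$.

By (c), $|\theta B|\le2\theta$ on $\overline{\B_2}$. So $\psi'$ has no zeros there, and $|\arg\psi'|<\theta+\arcsin2\theta<5\theta$ on $W\cap\overline{\B_2}$. Off $W$ we have $|B|\le\eps$. By compactness, the strict inequality $|\arg\psi|<5\theta$ persists there if $\eps$ is small. Thus (2) is preserved. By (c) and (e), for small $\eps$ the increment $\theta\psi B$ has norm at most $M^{-20}$ both in $C(\overline{\B_2})$ and in $H^2_2$.

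\emph{End of the stage.} Let $(E,\omega,\psi_{k+1})$ be the triple obtained after $L$ steps. The bounds on $\psi_{k+1}-\psi_k$ in (4) hold because $LM^{-20}=1/M$. By \eqref{eq:step}, on $E$ we have
\[
|\psi_{k+1}|\le e^{-\theta M/8}M^{-20}\le M^{-80}=M_{k+1}^{-20},
\]
and the bound on the argument has grown by at most $9\theta/M$. If the numbers $\eps$ were small enough, then (b) gives
\[
\|h_\omega-h_k\|^2\le4LK^2\beta^{3/2}M^2=4M^{-2}.
\]
Now apply Lemma \ref{lem:short} with $\eps=M^{-2}$ to obtain $E_{k+1}\subset E$ and $\omega_{k+1}$. Then $\|\omega_{k+1}\|_\infty\le2M^3\le M_{k+1}$ and $\|h_{k+1}-h_\omega\|\le3/M$. This completes the induction.

\emph{The limit.} By (4), $\psi_k$ converges uniformly and in $H^2_2$ to a function $f$, and $h_k$ converges to a vector $h$. We have $\|h-1\|\le\sum5/M_k<1$, so $h\ne0$. For every multiplier $\varphi$, (1) and (3) give
\[
|\la\varphi f,h\ra|=\lim_{k\to\infty}\Big|\int_{E_k}\varphi\,\psi_k\,\omega_k\,d\sigma\Big|\le\lim_{k\to\infty}\|\varphi\|_\infty M_k^{-19}=0 .
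\]
Hence $f$ is not cyclic.

On $\overline{\B_2}\setminus U_k$, the factors $1-\theta B$ introduced from stage $k$ onward are non-zero and differ from $1$ by summable amounts. So $f$ has no zeros there. The zero set of $f$ therefore lies in every $U_k$, which shows that it is a subset of the sphere of zero length. By (2), $|\arg f|\le\alpha$ on $\B_2$. The last assertion of the theorem follows from Lemma \ref{lem:length}.
\end{proof}

\section{Open Questions}

Our results do not characterize the cyclic vectors of $H^2_d$. They show that outerness is not necessary, and that outerness together with a condition on the size of the zero set as strong as zero length is not sufficient. Even the following special case of the characterization problem is left open here. It asks for an analogue of the Korenblum--Roberts theorem.

\begin{question}
Given a transversal curve $\gamma$ that does not satisfy \eqref{eq:gevrey}, for which singular measures $\nu$ is $S_{\gamma_*\nu}$ cyclic?
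\end{question}

Theorem \ref{thm:top} rules out a description of $N^+(H^2_d)$ by a complete metric. We do not know whether there is a description by countably many limit conditions.

\begin{question}
Is $N^+(H^2_d)$ a Borel subset of the space of holomorphic functions on $\B_d$?
\end{question}

\appendix

\section{Cutoff functions}

The following lemma is the only place where \eqref{eq:omega} is used. The cutoff is the standard infinite convolution; see \cite[Section 1.3]{Hor}.

\begin{lemma}\label{lem:cutoff}
For every $\tau>0$ there is a constant $C$ with the following property. For each $0<\ell\le1$ there is a real $C^\infty$ function $\kappa$, equal to $1$ on $[-\ell,\ell]$ and supported in $[-3\ell,3\ell]$, such that
\[
\|\kappa w\|_\Omega\le Ce^{\tau/\ell}\|w\|_\infty
\]
for every bounded holomorphic function $w$ on the disk $|t|<4\ell$.
\end{lemma}

\begin{proof}
Put $s=\tau/3$, $N=\lceil s/\ell\rceil$ and $a_k=s/(k+N)^2$. Then $\sum_{k\ge1}a_k\le\ell$. Let $\kappa$ be the convolution of $1_{[-2\ell,2\ell]}$ with the uniform probability densities on all the intervals $[-a_k,a_k]$, $k\ge1$. The derivative of the $k$-th density is a measure of total variation $1/a_k$. So
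\[
\|\kappa^{(k)}\|_\infty\le\frac1{a_1\cdots a_k}=s^{-k}(k!)^2\binom{k+N}k^2\le4^N(4/s)^k(k!)^2 .
\]
On $[-3\ell,3\ell]$, Cauchy's estimate gives
\[
|w^{(k)}|\le k!\,\ell^{-k}\|w\|_\infty\le e^{s/\ell}s^{-k}(k!)^2\|w\|_\infty .
\]
Since $4^N\le4e^{2s/\ell}$, the Leibniz rule yields $|(\kappa w)^{(k)}|\le A(5/s)^k(k!)^2$, where $A=4e^{\tau/\ell}\|w\|_\infty$.

Let $n\ne0$ and $x=\sqrt{s|n|/5}$. Integration by parts gives $|\widehat{\kappa w}(n)|\le A\inf_k(k!/x^k)^2$. Since $e^{x/2}\le2\sup_kx^k/k!$, we obtain
\[
|\widehat{\kappa w}(n)|\le4Ae^{-\sqrt{s|n|/5}},
\]
and this also holds for $n=0$. By \eqref{eq:omega}, the series $\sum_ne^{\Omega(|n|)-\sqrt{s|n|/5}}$ converges, which proves the lemma.
\end{proof}

\end{document}
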